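# Nash blowups do not resolve surface singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We answer the question of Semple and Nash negatively in dimension two, the last open dimension. We exhibit a singular toric surface that reappears as an open subset of its 571st Nash blowup. From it we obtain an isolated hypersurface singularity in affine 3-space that no number of Nash blowups resolves. In contrast, we prove that Nash blowups resolve every normal toric surface.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic zero. The *Nash blowup* of an equidimensional variety $X\subset\mathbb A^n$ is the closure of the graph of the Gauss map $x\mapsto T_xX$. It is independent of the embedding and commutes with restriction to open subsets. Semple [Se] and Nash (see [Sp]) asked whether iterating it always resolves singularities.

**Previous results.**

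- The answer is yes for curves (Nobile [No]).
- For surfaces, it is yes if one normalizes after every blowup (Spivakovsky [Sp], following González-Sprinberg and Hironaka).
- Castillo, Duarte, Leyton-Álvarez and Liendo found counterexamples in all dimensions at least four [C2], and a non-normal counterexample in dimension three [C3].
- For surfaces without normalization, the answer is yes for $z^r=x^py^q$ (Rebassoo [Re]). It is also yes for normal toric surfaces whose Hilbert basis lies on at most two segments, and for some further examples (Duarte–Snoussi [DS]).
- On toric varieties, the process uniformizes monomial valuations of maximal rank (González Pérez–Teissier [GT]; see also [Du]).

The question for surfaces remained open. The authors of [C3] report that extensive computer searches found no toric counterexample. We prove the following.

**Theorem A.** *Let*
$$\Gamma=\langle(5,0),\ (41,0),\ (0,2),\ (1581,71)\rangle\subset\mathbb Z^2 .$$
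*The 571st Nash blowup of the singular surface $X=\operatorname{Spec}k[\Gamma]\subset\mathbb A^4$ contains an open subset isomorphic to $X$. Hence no iterated Nash blowup of $X$ is smooth.*

**Theorem B.** *For every polynomial $H\in(x,y,z)^{2000}$, every iterated Nash blowup of the reduced surface*
$$(y^5-x^{11})^2=x^{636}z^{73}+H$$
*is singular at some point over the origin. For $H=x^{2000}+z^{2000}$, the origin is an isolated, hence normal, hypersurface singularity.*

Thus the normalizations in Spivakovsky's theorem cannot be omitted, even when the initial surface is normal. Products with affine spaces give normal counterexamples in every dimension at least two.

**Theorem C.** *Finitely many Nash blowups, without normalization, resolve every normal toric surface.*

**Method.** Our chart computations resemble the exchange method of [C1]. That paper studies Nash charts by replacing one element of a basis at a time. For cones over smooth polytopes with Hilbert basis at height one, it shows that a chart is determined by a corner and its nearest lattice neighbours.

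We study unions of parallel arithmetic progressions in the plane, which are projections of the configurations defining rational normal scrolls. Again only the first terms of each progression matter, so long sequences of blowups reduce to a subtractive algorithm. The strategy of finding a chart isomorphic to the original variety comes from [C2]. The passage from Theorem A to Theorem B is in the spirit of Teissier's overweight deformations [Te].

**Notation.** Angle brackets denote the generated monoid. For $m,n\in\mathbb Z^2$, put $[m,n]=\det(m,n)$, and write $m\parallel n$ if $[m,n]=0$.

## 2. Charts and three exchange rules

Let $R$ be a finitely generated two-dimensional $k$-domain, and let $f_1,f_2\in R$ be algebraically independent. Let $\partial_1,\partial_2$ be the derivations of $\operatorname{Frac}R$ with $\partial_if_j=\delta_{ij}$.

**Lemma 1.** *The ring $R'=R[\partial_1R,\partial_2R]$ is the coordinate ring of an affine open subset of the Nash blowup of $\operatorname{Spec}R$.*

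*Proof.* Extend $f_1,f_2$ to generators $f_1,\dots,f_n$ of $R$. Consider the chart of the Grassmannian consisting of planes that project isomorphically to the first two coordinates. In this chart the Gauss map has coordinates $\partial_if_j$ for $j\ge3$. The closure of its graph therefore has coordinate ring $R[\partial_if_j]=R'$. ∎

We call $R'$ a *Nash chart* of $R$. Suppose $R=k[S]$, with $S\subset\mathbb Z^2$ a finitely generated monoid, and take $f_1=\chi^a$, $f_2=\chi^b$ with $a\nparallel b$. Then
$$\partial_1\chi^m=\frac{[m,b]}{[a,b]}\chi^{m-a},\qquad \partial_2\chi^m=\frac{[a,m]}{[a,b]}\chi^{m-b}.$$
This gives the standard description [GT]: $R'=k[S_{a,b}]$, where
$$S_{a,b}=\big\langle\, a,\ b,\ \ m-a\ \ (m\nparallel b),\ \ m-b\ \ (m\nparallel a)\,\big\rangle\supset S.\tag{1}$$
Here $m$ may run over $S$ or over any generating set of $S$. We call $a,b$ the *pivots*. A vector is *admissible* if it is parallel to neither pivot.

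Put $\delta=b-a$. We say that $S$ has *shape* $(a,b\mid c_1,\dots,c_r)$ if it is generated by $a$, $b$, all the $c_i$ and $c_i+\delta$, and possibly finitely many further elements $c_i+j\delta$ with $j\geq2$.

**Lemma 2 (repeat).** *Let $S$ be generated by $a,b,c_1,\dots,c_r$ and possibly some elements $c_i+j(b-a)$ with $j\ge1$. If all $c_i$ are admissible for $(a,b)$, then $S_{a,b}$ has shape $(a,b\mid c_1-b,\dots,c_r-b)$.*

*Proof.* Subtracting $b$ or $a$ from $c_i+j\delta$ gives $(c_i-b)+j\delta$ or $(c_i-b)+(j+1)\delta$, respectively. For $j=0$, both subtractions occur in (1). ∎

In the next two lemmas, $\delta$ is any vector, and $S$ is generated by $x_i$ and $x_i+\delta$ for $0\le i\le r$, together with finitely many elements $x_i+j\delta$ with $j\geq2$. We call the $x_i$ the *bases*. A monoid of shape $(a,b\mid c_1,\dots,c_r)$ is of this form, with $\delta=b-a$ and bases $a,c_1,\dots,c_r$ in any order.

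**Lemma 3 (switch).** *Let $a=x_0$ and $b=x_1$ be independent, and suppose that every element of $C=\{a+\delta,x_2,\dots,x_r\}$ is admissible. Then $S_{a,b}$ is generated by $a$, $b$, the elements $c-b$ and $c-a$ for $c\in C$, and possibly $b+\delta-a$. In particular, it has shape*
$$(a,b\mid a+\delta-b,\ x_2-b,\dots,x_r-b).$$

*Proof.* Let $S'$ be generated by the listed elements, including $b+\delta-a$ exactly when $\delta\nparallel b$. Then $S'\subset S_{a,b}$, and $\delta=(a+\delta)-a\in S'$.

Apart from $a$ and $b$, each generator of $S$ is $c+j\delta$ with $c\in C$, or $b+(j+1)\delta$, for some $j\ge0$. Since $\delta\in S'$, every difference that (1) forms from these generators lies in $S'$. The shape follows from $b+\delta-a=(a+\delta-b)+2(b-a)$. ∎

**Lemma 4 (close).** *Suppose that $x_0+2\delta\in S$ and that none of $\delta,x_1,\dots,x_r$ is parallel to $x_0$. Then*
$$S_{x_0,\,x_0+\delta}=\langle x_0,\ \delta,\ x_1-x_0-\delta,\dots,x_r-x_0-\delta\rangle .$$

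*Proof.* Formula (1) subtracts $x_0+\delta$ from $x_0+2\delta$ and from $x_1,\dots,x_r$. This proves "$\supset$". Conversely, subtracting a pivot from $x_i+j\delta$ gives an element of the right side, with the single exception of $x_0-(x_0+\delta)$. That subtraction does not occur in (1). ∎

## 3. Proof of Theorem A

Put
$$u=(1,0),\qquad w=(0,2),\qquad e=5u-w=(5,-2),\qquad g=(1541,71).$$
Then $\Gamma=\langle5u,41u,w,g+40u\rangle$. These four generators are minimal, so $X$ has embedding dimension four at the origin and is singular.

**Step 1 (8 blowups).** Use the pivots $(5u,w)$ eight times. By (1) and induction, after $n\le8$ blowups the monoid is generated by
$$5u,\qquad(41-5n)u,\qquad w,\qquad g+(40-5n)u+je\quad(0\le j\le n).$$
Indeed, the last vectors have positive first coordinate and odd second coordinate, so they are admissible. From $(41-5n)u$, only $5u$ is subtracted. We arrive at
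$$\Delta=\langle u,\ w,\ g,\ g+e,\dots,g+8e\rangle .$$

The remaining steps apply equally to
$$\Delta'=\langle u,\ w,\ g,\ g+e,\ g+w-u\rangle,$$
which we need in Section 4. Put $r=8$ for $\Delta$ and $r=1$ for $\Delta'$.

**Step 2 (540 blowups).** Use the pivots $(u,w)$ 540 times. All the vectors $g+je-nw$ are admissible, for the same reason as before. By Lemma 2 we reach the shape
$$(u,w\mid p,\ p+e,\dots,p+re),\qquad p=g-540w=(1541,-1009).$$

**Step 3 (2 blowups).** Apply Lemma 3 with pivots $(u,p)$. The vector $w$ is admissible. So is $p+je$ for $j\geq1$, since its second coordinate is odd and $[p,e]=1963$. The resulting generators $je$ and $je+p-u$ with $j\ge2$ are redundant, so the new shape is $(u,p\mid w-p,\ e)$.

Both $w-p$ and $e$ are admissible. Lemma 2 therefore gives the shape $(u,p\mid q,\ e-p)$, where
$$q=w-2p=(-3082,2020),\qquad e-p=(-1536,1007).$$

**Step 4 (20 blowups).** We perform five rounds. In each round we use a pair of pivots $(q,b)$ a total of $n$ times, first by Lemma 3 and then by Lemma 2. If $C=\{c_1,c_2\}$ is the set in Lemma 3, the round ends with shape
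$$(q,b\mid c_1-nb,\ c_2-nb).$$
In the first round, $b=e-p$, $c_1=q+p-u$ and $c_2=u$. Each later round is obtained from the previous one by
$$(b,c_1,c_2)\longmapsto(c_1-nb,\ b,\ c_2-nb).$$

| Round | $b$ | $c_1$ | $c_2$ | $n$ |
|---|---|---|---|---|
| 1 | $(-1536,1007)$ | $(-1542,1011)$ | $(1,0)$ | 1 |
| 2 | $(-6,4)$ | $(-1536,1007)$ | $(1537,-1007)$ | 4 |
| 3 | $(-1512,991)$ | $(-6,4)$ | $(1561,-1023)$ | 8 |
| 4 | $(12090,-7924)$ | $(-1512,991)$ | $(13657,-8951)$ | 1 |
| 5 | $(-13602,8915)$ | $(12090,-7924)$ | $(1567,-1027)$ | 6 |

The relevant determinants are as follows.

| Round | $[q,b]$ | $[q,c_1]$ | $[q,c_2]$ | $[b,c_1]$ | $[b,c_2]$ |
|---|---|---|---|---|---|
| 1 | −854 | −1062 | −2020 | −102 | −1007 |
| 2 | −208 | −854 | −1166 | 102 | −106 |
| 3 | −22 | −208 | −334 | −102 | −175 |
| 4 | −32 | −22 | −158 | 102 | 478 |
| 5 | 10 | −32 | −126 | −102 | −551 |

All entries are nonzero, and $[q,b]$ never divides $[q,c_i]$. Hence every vector $c_i-jb$ is admissible, and the lemmas apply. We end with shape $(q,b\mid c,d)$, where $b=(-13602,8915)$ and
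$$c=(93702,-61414),\qquad d=(83179,-54517),\qquad \delta=b-q=(-10520,6895).$$

**Step 5 (1 blowup).** Before the last blowup of Step 4, the monoid contained $c+b+\delta$. Since $[c+b+\delta,\,b]=92\ne0$, it now contains $c+b+\delta-q=c+2\delta$. Moreover,
$$[c,\delta]=10,\qquad[c,q]=92,\qquad[c,d]=3172.$$
Lemma 4 with $x_0=c$ yields the monoid generated by
$$\begin{aligned}\delta&=(-10520,6895), & q-c-\delta&=(-86264,56539),\\ c&=(93702,-61414), & d-c-\delta&=(-3,2).\end{aligned}$$
These are, in order, the images of $(5,0)$, $(41,0)$, $(0,2)$, $(1581,71)$ under
$$L=\begin{pmatrix}-2104&46851\\1379&-30707\end{pmatrix},\qquad\det L=64607528-64607529=-1.$$

After $8+540+2+20+1=571$ blowups we have therefore reached $L\Gamma\cong\Gamma$. ∎

## 4. Proof of Theorem B

The cycle contracts a suitable weight geometrically. We show that, as a result, perturbations of sufficiently large weight never affect it.

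### 4.1. The weight

Let $\kappa$ be the positive root of $1379\kappa^2+28603\kappa-46851=0$, so that $1.5<\kappa<1.55$. Put $v(i,j)=i+\kappa j$. Since
$$L^{-1}=\begin{pmatrix}30707&46851\\1379&2104\end{pmatrix},$$
we have $v\circ L=\lambda^{-1}v$, where $\lambda=30707+1379\kappa>30000$. As $\lambda$ is an algebraic unit greater than $1$, it is irrational. Hence $\kappa$ is irrational and $v$ is injective on $\mathbb Z^2$.

Start from $S_0=\Delta'$ and follow Steps 2–5, which take 563 blowups and end at $L\Gamma$. Then follow the images of the whole cycle under $L,L^2,\dots$. This gives an infinite chain
$$S_0\subset S_1\subset\cdots,\qquad S_{n+1}=(S_n)_{a_n,b_n}.$$
Each $S_n$ lies in some $L^j\Gamma$, so $v>0$ on $S_n\setminus\{0\}$.

If $m,m'\in S$ are independent, then $m+m'-a-b\in S_{a,b}$. Indeed, after possibly interchanging them, we have $m\nparallel b$ and $m'\nparallel a$. It follows that $v(a_n+b_n)$ is nonincreasing. The sum of the pivots has weight less than $8.1$ in Step 1, and weight at most $v(u+w)<4.1$ in Steps 2–5. Consequently
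$$\sum_{n\ge0}v(a_n+b_n)<\frac{8\cdot8.1+563\cdot4.1}{1-\lambda^{-1}}<2400.\tag{2}$$

### 4.2. Stability

Let $K$ be the field of formal series $\sum_{m\in\mathbb Z^2}c_m\chi^m$ that have only finitely many terms of weight below any given bound. It is complete for the valuation $\nu$ given by the least weight of a term. Put $I_T=\{f:\nu(f)\ge T\}$ and $\mathcal O=I_0$.

For a finitely generated two-dimensional subalgebra $R\subset K$ and $T>0$, write
$$R\equiv_TS\quad\text{if}\quad R+I_T=k[S]+I_T.$$

**Lemma 5.** *Suppose that $v\ge0$ on $S_{a,b}$, that $R\equiv_TS$, and that $T'=T-v(a+b)>0$. Then $R$ has a Nash chart $R'$ with $R'\equiv_{T'}S_{a,b}$.*

*Proof.* The rule $\{\chi^m,\chi^n\}=[m,n]\chi^{m+n}$ defines a continuous alternating biderivation of $K$, and $\{\mathcal O,I_T\}\subset I_T$. Choose $f_1,f_2\in R$ congruent to $\chi^a,\chi^b$ modulo $I_T$. Then
$$\{f_1,f_2\}=[a,b]\chi^{a+b}(1+\varepsilon),\qquad\varepsilon\in I_{T'}.$$
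This is nonzero, so $f_1,f_2$ are algebraically independent. For $h\in R$ we have
$$\partial_1h=\{h,f_2\}/\{f_1,f_2\},\qquad\partial_2h=\{f_1,h\}/\{f_1,f_2\}.$$

Let $h\in R$ and $h_0\in k[S]$ be congruent modulo $I_T$. The element $\{h_0,\chi^b\}/\{\chi^a,\chi^b\}$ lies in $k[S_{a,b}]\subset\mathcal O$. Therefore
$$\partial_1h\equiv\{h_0,\chi^b\}/\{\chi^a,\chi^b\}\pmod{I_{T'}},$$
and similarly for $\partial_2h$. Every $h$ has such an $h_0$, and conversely. So $R[\partial_1R,\partial_2R]$ and $k[S_{a,b}]$ have the same image in $\mathcal O/I_{T'}$. ∎

**Proposition 6.** *If $R\equiv_{3100}\Delta'$, then every iterated Nash blowup of $\operatorname{Spec}R$ is singular at the centre of $\nu$.*

*Proof.* By Lemma 5 and (2), there are successive Nash charts $R_n$ with $R_n\equiv_{700}S_n$. For infinitely many $n$ we have $S_n=L^j\Gamma$ with $j\ge1$. Its four minimal generators then have weight less than $1700/\lambda<1$. Thus
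$$R_n/(R_n\cap I_{700})\cong k[S_n]/(k[S_n]\cap I_{700})$$
is a local ring of embedding dimension four, and $R_n$ is singular at the centre of $\nu$. The Nash blowup is an isomorphism over smooth points, so the same holds for every $n$. ∎

### 4.3. The hypersurface

Write $s=\chi^{(1,0)}$ and $t=\chi^{(0,1)}$. Put $\mu=s^{1535}t^{73}$, so that $1644<\nu(\mu)<1649$. Let
$$F=(y^5-x^{11})^2-x^{636}z^{73}-H,$$
and substitute
$$x=s^5,\qquad z=t^2,\qquad y_0=s^{11}(1+\mu)^{1/5}.$$
Since $y_0^5-x^{11}=s^{1590}t^{73}$, we get $F(x,y_0,z)=-H(x,y_0,z)$, which has valuation at least $6000$. The derivative
$$F_y(x,y_0,z)=10y_0^4s^{55}\mu-H_y(x,y_0,z)$$
has valuation $99+\nu(\mu)<1750$. By Hensel's lemma there is a root $y\in K$ of $F(x,\cdot,z)$ with $\nu(y-y_0)>4250$. Hence
$$y\equiv s^{11}+\tfrac15s^{1546}t^{73}\pmod{I_{3200}}.$$

The subring $k[x,y,z]\subset K$ is the coordinate ring of an irreducible component of $\{F=0\}$, and $\nu$ is centred at the origin. Apply Lemma 1 twice with the functions $x,z$. The resulting ring is
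$$R=k[x,z,y,y_x,y_z,y_{xx},y_{xz},y_{zz}].$$
Each of $\partial_x=(5s^4)^{-1}\partial_s$ and $\partial_z=(2t)^{-1}\partial_t$ lowers $\nu$ by at most $5$. So, modulo $I_{3100}$ and up to nonzero scalar factors, the generators are:
$$\begin{aligned}
y&:\ s^{11}+\alpha\, xz\chi^g, & y_x&:\ s^6+\beta\, z\chi^g, & y_{xx}&:\ \sigma:=s(1+\gamma\mu),\\
y_z&:\ x\chi^g, & y_{xz}&:\ \chi^g, & y_{zz}&:\ \chi^{g+e}.
\end{aligned}$$
Here $\alpha,\beta,\gamma$ are nonzero rational numbers. The image of $R$ in $\mathcal O/I_{3100}$ is therefore generated by $s^5,s^6,\sigma,t^2,\chi^g,\chi^{g+e}$. Modulo $I_{3100}$ we have
$$\sigma^5\equiv s^5+5\gamma\chi^{g+w-u},\qquad\sigma^6\equiv s^6+6\gamma t^2\chi^g.$$
So the same image is generated by
$$\sigma,\quad t^2,\quad\chi^g,\quad\chi^{g+e},\quad\chi^{g+w-u}.\tag{3}$$

The substitution $s\mapsto\sigma$, $t\mapsto t$ defines a continuous endomorphism $\psi$ of $K$. The map $\psi-\mathrm{id}$ raises valuations by at least $\nu(\mu)$, so $\psi$ is an automorphism preserving $\nu$. The last three monomials in (3) have valuation greater than $1600$, so $\psi$ fixes them modulo $I_{3100}$. Thus
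$$\psi^{-1}(R)\equiv_{3100}\Delta'.$$

By Proposition 6, every Nash iterate of our component is singular over the origin. It is a component of the corresponding iterate of the whole surface, which is therefore singular there too.

Finally, let $H=x^{2000}+z^{2000}$ and $G=x^{636}z^{73}+H$. At a point where $F$ and its partial derivatives vanish, $F_y=0$ gives $y^5=x^{11}$ or $y=0$.

- If $y^5=x^{11}$, then $G=xG_x=zG_z=0$. These are three independent linear equations in the three monomials of $G$, because $636+73\ne2000$. Hence $x=y=z=0$.
- If $y=0$, then $F_x$ is $x^{21}$ times a unit near the origin. So near the origin $x=0$, and then $F=0$ gives $z=0$.

The origin is thus an isolated singularity. ∎

## 5. Proof of Theorem C

It suffices to treat $\operatorname{Spec}k[S]$, where $S$ is the set of lattice points in a pointed two-dimensional rational cone.

For a pointed monoid, the finitely many pointed charts (1) cover the Nash blowup [GT, Propositions 32 and 60]. If the theorem failed, König's lemma would give an infinite chain of singular pointed charts. Their union is pointed, so it is nonnegative for some total group order on $\mathbb Z^2$. Fix such an order.

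By (1), the pivots $a<b$ at each step are then forced: $a$ is the least nonzero element, and $b$ is the least element not parallel to $a$. Write $S^+=S_{a,b}$. Call $S$ *good* if some iterate of $S\mapsto S^+$ is generated by two elements. We must show that normal monoids are good.

A *$\delta$-string* with *base* $m$ and *length* $\ell$ is a set $\{m,m+\delta,\dots,m+\ell\delta\}$. For positive $x,y,\delta$, say that $S$ has *type* $(x,y;\delta)$ if it is generated by finitely many $\delta$-strings with bases in $\langle x,y\rangle\setminus\{0\}$, including strings of positive length based at $x$ and at $y$.

The definition is symmetric in $x$ and $y$; when analysing a type, we take $x\le y$. The type is *special* if $x\parallel y$, or $x\parallel\delta$, or $y=x+\delta$.

### 5.1. The first blowup

**Lemma 7.** *If $S$ is normal, then $S^+$ has a type or is generated by at most three elements.*

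*Proof.* Order the Hilbert basis by slope. Then $h_{i-1}+h_{i+1}=n_ih_i$ with $n_i\ge2$, so
$$h_{i+1}-h_i=(h_i-h_{i-1})+(n_i-2)h_i.$$
These differences are nondecreasing, so the two least basis elements are adjacent. Index the basis so that $a=h_0$ and $b=h_1$.

The same recurrence gives $h_i\in h_2+\langle b,h_2-b\rangle$ for $i\ge2$, and symmetrically for $i\le-1$. Hence
$$S^+=\langle a,\ b,\ h_{-1}-b,\ h_{-1}-a,\ h_2-b,\ h_2-a\rangle,$$
where terms that do not exist are omitted.

Put $\delta=b-a$ and $n=n_1$. The last two generators are $(n-2)b+\delta$ and $(n-2)b+2\delta$. If $n=2$, then $S^+=\langle a,\delta,h_{-1}-b\rangle$. If $n>2$, they are the last two terms of the string with base $(n-2)a$ and length $n$, whose other terms lie in $\langle a,b\rangle$. So if $n>2$, or if $h_2$ does not exist, $S^+$ has type $(a,h_{-1}-b;\delta)$, or type $(a,a;\delta)$ when $h_{-1}$ does not exist. ∎

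### 5.2. Evolution of types

We use the following observation:
$$m\ne0\ \text{ and }\ m,\ m+b-a\in S\quad\Longrightarrow\quad m-a\in S^+.\tag{4}$$
Otherwise (1) would give $m\parallel b$ and $m+b-a\parallel a$. This forces $m=-b$, which is negative.

**Lemma 8.** *A monoid $\langle x,y,z\rangle$ with $x\parallel y$ is good. So is every monoid of special type.*

*Proof.* In the first case, if $x<y$, the next monoid is $\langle x,y-x,z\rangle$. This is Euclid's algorithm, which terminates. Now consider a special type.

*Case $x\parallel y$.* The pivots are $x$ and $x+\delta$. By (4), a string with base $m$ produces a string with base $m-x$. If $\delta\in S^+$, then $S^+=\langle x,y-x,\delta\rangle$, which is good. Otherwise, if $y>x$, then $S^+$ has type $(x,y-x;\delta)$, because $y+\delta\nparallel x+\delta$. Euclid's algorithm reduces us to $x=y$. From then on, each base $\alpha x$ is lowered to $(\alpha-1)x$ at each step, while the pivots are retained. We eventually reach $\langle x,\delta\rangle$ or $\langle x,x+\delta\rangle$.

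*Case $y=x+\delta$.* Every string extends downward inside $S$ to one based at a multiple of $x$. So $S$ has type $(x,x;\delta)$.

*Case $x\parallel\delta$.* The pivots are $x$ and $y$, and (1) gives $S^+=\langle x,\delta,y,y+\delta-x\rangle$. If $\delta=x$, this has two generators. Otherwise it has type $(x,y;\delta-x)$ or $(\delta,y+\delta-x;x-\delta)$, according as $\delta>x$ or $\delta<x$. We stay in this case and run Euclid's algorithm on $x,\delta$. ∎

We attach a *triple* $a<b<c$ to each remaining monoid. For a nonspecial type it is $\{x,y,x+\delta\}$. For a monoid with three pairwise independent generators it is the set of generators. In both cases the pivots are $a,b$, and $a$ is parallel to neither $b$ nor $c$.

**Lemma 9.** *One of the following holds:*

- **(F)** *$S^+$ has type $(a,c-b;b-a)$;*
- **(C)** *$S^+=\langle a,b-a,c-b\rangle$.*

*Alternative* (F) *holds unless $S$ is given by a type with $b=x+\delta$ and a string of length at least two based at $x$. If $S$ is given by three generators, or by just two strings based at $x$ and $y$, then in* (F) *the monoid $S^+$ is generated by $\{a,b\}$ and one string based at $c-b$.*

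*Proof.* For three generators, $S^+=\langle a,b,c-b,c-a\rangle$.

Suppose $b=y$ and $c=x+\delta$. Then $c-b\in S^+$, and $c-a=\delta\in S^+$ by (4). As in Lemma 3, $S^+$ is generated by $a,b,c-b,c-a$ and possibly $y+\delta-x$. This is (F).

Suppose $b=x+\delta$, and put $y'=y-b$. Then $y'\in S^+$, and $y'+\delta\in S^+$ by (4). Consider a string with base $m=\alpha x+\beta y$ and length $\ell$, and put $m'=(\alpha+\beta-1)x+\beta y'$. The string contributes elements $m'+j\delta$ with
$$\max(\beta-1,0)\le j\le\beta+\ell.$$
By (4), all those with $\beta\le j<\beta+\ell$ occur. Those with $0\le j\le\beta$ lie in $\langle x,y',y'+\delta\rangle$. So the contribution extends inside $S^+$ to a string based at $m'$.

We have $m'=0$ only when $m=x$. Such a string contributes only $0$ if $\ell\le1$. If $\ell\ge2$, it contributes $\delta$, and (C) holds. ∎

### 5.3. Termination

Suppose a normal monoid is not good. By Lemmas 7–9 it gives an infinite sequence of triples, with no special type and no three-generator monoid having parallel generators. We label a step (C) only in the exceptional situation of Lemma 9.

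The primitive relation of a triple has one of three forms:
$$\begin{aligned}
&\text{(I)}&&Na=Pb+Qc,&&N>P+Q;\\
&\text{(II)}&&Nb=Pa+Qc,&&N>Q;\\
&\text{(III)}&&Nc=Pa+Qb,&&N<P+Q.
\end{aligned}$$
The coefficients are positive, except that $P=0$ is allowed in (II). Put
$$D=\max(N,P+Q),\qquad\rho=N+\max(P,Q),\qquad E=N+P+Q,\qquad W=\min(D,\rho-1).$$
Then $W=D$, except in form (III) with $N\le\min(P,Q)$. In that exceptional case $c\ge a+b$.

Consider an (F)-step, and put $c'=c-b$ and $c''=c-a$. The cases of equality omitted below all give special types.

*If $c>a+b$,* the new triple is $\{a,b,c'\}$, with least element $a$.

- (I) becomes $Na=(P+Q)b+Qc'$. This has form (I), with the same $W$ and larger $E$.
- (II) becomes $(N-Q)b=Pa+Qc'$. Here $D$ and $\rho$ do not increase, and $E$ decreases.
- (III) becomes $Nc'=Pa+(Q-N)b$. If $N<Q$, then $D$ and $\rho$ do not increase, and $E$ decreases. If $N>Q$, the new $D$ is $P<W$.

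*If $c<a+b$,* then $W=D$, and the new triple is $c'<a<c''$.

- (I) becomes $(P+Q)c''=Pc'+(N-P-Q)a$, and $D$ decreases.
- (II) becomes $(N-Q)c''=Nc'+(P+Q-N)a$, with the same $D$. If $P+Q>N$, then $E$ decreases. If $P+Q<N$, the new form is (I).
- (III) becomes $Qc'+(N-Q)c''=(P+Q-N)a$, and $D$ decreases.

Thus an (F)-step never increases $W$. While $W$ stays constant, $E$ decreases until form (I) is reached. After that the form remains (I) and $E$ increases, although $E<2W$. So there is no infinite run of (F)-steps, and there must be infinitely many (C)-steps.

After the first (C)-step, every monoid is given by three generators or by two strings. By Lemma 9, each later (C)-step directly follows an (F)-step with $c<a+b$, since otherwise the string with the smaller base has length one. By the list above, the value of $D$ just before this (C)-step is at most the value of $W$ before that (F)-step.

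A (C)-step turns the relation $\alpha a+\beta b+\gamma c=0$ into
$$(\alpha+\beta+\gamma)a+(\beta+\gamma)(b-a)+\gamma(c-b)=0.$$
The number $\rho$ is the largest difference between two coefficients of the relation written in this way. Hence
$$\rho_{\rm new}=\max(|\alpha|,|\beta|,|\alpha+\beta|)\le D,$$
and $W_{\rm new}\le D-1$. Each such pair of steps therefore strictly decreases the positive integer $W$. This cannot happen infinitely often, and Theorem C follows. ∎

The same proof shows that every pointed monoid with three generators is good, in agreement with Rebassoo's theorem. The embedding dimension four in Theorem A is therefore the smallest possible for a toric surface with a torus-fixed point.
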